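\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[small]{titlesec}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Hyp}[Thm]{Hypothesis}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Div}{\operatorname{div}}

\title{Rough Transport Perturbations of Inviscid, Compressible Fluids:\\ Existence and Uniqueness of Bounded Weak Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a transport noise restores well-posedness for systems of conservation laws in two or more space dimensions, including the compressible Euler equations. The noise is the divergence-free Kraichnan field, white in time and with spatial H\"older exponent $\alpha<\frac12$. Its intensity may be arbitrarily small. Bounded weak solutions are pathwise unique, and they automatically satisfy the entropy inequalities. For $\alpha$ below an explicit threshold, they exist up to a positive stopping time for all measurable data with values in a compact subset of the state space. They are global with high probability when the noise is strong. If the flux is globally Lipschitz, the problem is globally well posed for all square integrable data and every positive intensity. This covers the three dimensional ultra-relativistic Euler equations. The proof combines an averaged It\^o product rule with a time splitting argument, and relies on the anomalous regularization of the Kraichnan model.
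\end{abstract}

\section{Introduction}
We study a system of conservation laws on the torus $\T^d=(\R/2\pi\Z)^d$, $d\geq2$, whose unknowns are stirred by a random incompressible velocity field:
\begin{equation}\label{Eq:System}
dU+\Div F(U)\,dt+A\sum_{l}\sigma_l\cdot\nabla U\circ d\beta_l=0,\qquad U(0)=U_0.
\end{equation}
Here $U$ takes values in $\R^D$, the $\beta_l$ are independent Brownian motions, the $\sigma_l$ are divergence-free vector fields, and $A>0$ is the intensity of the noise. The guiding example is the barotropic Euler system. With $U=(\rho,\rho u)$ and $W=A\sum_l\sigma_l\beta_l$, it reads
\begin{equation}\label{Eq:Euler}
\begin{cases}
d\rho+\Div\big(\rho\,(u\,dt+\circ\, dW)\big)=0,\\
d(\rho u)+\Div\big(\rho u\otimes(u\,dt+\circ\, dW)\big)+\nabla p(\rho)\,dt=0.
\end{cases}
\end{equation}
Formally the noise only rearranges the values of $U$, so it conserves mass, momentum and energy.

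Without noise, \eqref{Eq:Euler} is ill posed in the class of bounded weak solutions, even when an entropy inequality is imposed. It is natural to ask whether some noise restores well-posedness. We show that the Kraichnan noise does, provided it is rough enough in space.

\subsection{Hypotheses and Related Work}
We begin with the flux and the noise.

\begin{Hyp}\label{Hyp:Flux}
The state space $\Oc\subset\R^D$ is open and convex. The flux $F=(F^1,\dots,F^d):\Oc\to\R^{D\times d}$ is locally Lipschitz.
\end{Hyp}

\begin{Hyp}\label{Hyp:Noise}
Let $0<\alpha<\frac12$. For each pair $\pm k\in\Z^d\setminus\{0\}$, fix an orthonormal basis $\{e_{k,i}\}_{i=1}^{d-1}$ of $k^\perp$. The family $\{\sigma_l\}$ consists of the fields
\[
\sqrt2\,|k|^{-\frac d2-\alpha}e_{k,i}\cos(k\cdot x),\qquad \sqrt2\,|k|^{-\frac d2-\alpha}e_{k,i}\sin(k\cdot x).
\]
\end{Hyp}

The local existence result uses one more restriction.

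\begin{Hyp}\label{Hyp:Small}
The exponent satisfies $d\alpha<3(1-\alpha)(1-2\alpha)$.
\end{Hyp}

This means $\alpha<\frac13$ for $d=2$ and $\alpha<1-\frac1{\sqrt2}$ for $d=3$. In any dimension it holds for small $\alpha$. We do not assume that the system is hyperbolic.

Let $P_k$ be the orthogonal projection onto $k^\perp$. The covariance of the noise is
\begin{equation}\label{Eq:Cov}
\sum_l\sigma_l(x)\otimes\sigma_l(y)=\sum_{k\neq0}|k|^{-d-2\alpha}P_k\,e^{ik\cdot(x-y)}.
\end{equation}
By the symmetries of the lattice, it equals $2\kappa I$ at $x=y$, for some $\kappa>0$. This is the periodic Kraichnan model \cite{Kr,LR}. As usual, \eqref{Eq:System} is understood in its It\^o form
\begin{equation}\label{Eq:Ito}
dU+\Div F(U)\,dt+A\sum_l\sigma_l\cdot\nabla U\,d\beta_l=A^2\kappa\Delta U\,dt.
\end{equation}
The Laplacian is not a viscosity. In the formal balance law for any function of $U$, its dissipation is cancelled exactly by the It\^o correction.

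The deterministic problem has two well known obstructions. First, bounded entropy solutions of the Euler equations are not unique \cite{DS}, even for Riemann data \cite{CDK}. Second, a linear symmetric hyperbolic system propagates $L^\infty$ bounds only if its matrices commute \cite{Br}. There is no general local existence theory for bounded data.

For stochastically forced Euler equations, the existence results provide local smooth solutions \cite{BM}, measure-valued solutions \cite{HKS}, and entropy martingale solutions in one dimension \cite{BV}. Non-uniqueness of weak solutions persists under such forcing \cite{BFH,CFF}. For the incompressible equations it also persists under smooth transport noise \cite{HLP}. Transport noise is known to restore uniqueness for linear transport equations \cite{FGP} and for scalar conservation laws with irregular flux \cite{GM}. It can also delay blow-up in viscous equations \cite{FL}.

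The closest work concerns the Kraichnan noise. Coghi and Maurelli \cite{CM} discovered that it is coercive, on average, in a negative Sobolev norm, and used this to prove existence and uniqueness results for the two dimensional vorticity equation. Other active scalars are treated in \cite{BGM}. Galeati, Grotto and Maurelli \cite{GGM} proved the coercivity in $H^{-s}(\R^d)$ for $0<s<\frac d2$; see also \cite{DGP,Ro}. Proposition \ref{Prop:Coercive} is a periodic version of their estimate, for a somewhat larger range of $s$. Our uniqueness proof follows the strategy of \cite{CM}.

Active scalars inherit $L^p$ bounds from their transport structure. Systems such as \eqref{Eq:Euler} have no maximum principle, and our main new estimate is a supremum bound which takes its place. We know of no earlier well-posedness result in a class of bounded weak solutions for the multidimensional compressible Euler equations, with or without noise.

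\subsection{Weak Solutions and the Main Results}
Fix a probability space $(\Omega,\F,\p)$ and a complete, right continuous filtration $\{\F_t\}$ with respect to which the $\beta_l$ are independent Brownian motions. The initial data are deterministic.

\begin{Def}\label{Def:Sol}
A pair $(U,\tau)$ is a bounded weak solution of \eqref{Eq:System} if:
\begin{enumerate}
\item $\tau$ is a stopping time with values in $[0,\infty]$, and $U$ is an adapted process with continuous paths in $H^{-2}(\T^d)$.
\item There is a deterministic compact set $K'\subset\Oc$ such that $U(\omega,t,x)\in K'$ for almost every $(\omega,t,x)$ with $t\leq\tau(\omega)$.
\item For every smooth $\phi:\T^d\to\R^D$, almost surely, for all finite $t\leq\tau$,
\[
\int (U(t)-U_0)\cdot\phi=\int_0^t\!\!\int\big[F(U):\nabla\phi+A^2\kappa\,U\cdot\Delta\phi\big]+A\sum_l\int_0^t\!\!\int U\cdot(\sigma_l\cdot\nabla\phi)\,dx\,d\beta_l.
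\]
\end{enumerate}
If $F$ is globally Lipschitz on $\R^D$, we call $U$ an $L^2$ solution if Parts 1 and 3 hold with $\tau=\infty$, and $U\in L^2(\Omega\times(0,T)\times\T^d)$ for every $T$.
\end{Def}

The definition contains no admissibility condition. When $F$ is $C^1$, a \emph{convex entropy pair} consists of a convex $\eta\in C^2(\Oc)$ and $q\in C^1(\Oc;\R^d)$ with $Dq^i=D\eta\,DF^i$. We say that $(U,\tau)$ satisfies the corresponding \emph{entropy inequality} if, for every smooth $\varphi\geq0$, the process
\begin{equation}\label{Eq:Entropy}
\int\big[\eta(U_0)-\eta(U(t))\big]\varphi+\int_0^t\!\!\int\big[q(U)\cdot\nabla\varphi+A^2\kappa\,\eta(U)\Delta\varphi\big]+A\sum_l\int_0^t\!\!\int\eta(U)\,\sigma_l\cdot\nabla\varphi\,dx\,d\beta_l
\end{equation}
agrees, for almost every $(\omega,t)$ with $t\leq\tau$, with a nonnegative, nondecreasing process.

\begin{Thm}\label{Thm:Main}
Assume Hypotheses \ref{Hyp:Flux} and \ref{Hyp:Noise}. Let $A>0$, and let $U_0$ be measurable with values in a compact set $K\subset\Oc$.
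\begin{enumerate}
\item Any two bounded weak solutions $(U,\tau)$ and $(U',\tau')$ with data $U_0$ coincide almost surely up to time $\tau\wedge\tau'$.
\item Every bounded weak solution satisfies $\E\int_0^{T\wedge\tau}\|U\|_{H^r}^2\,dt<\infty$ for all $r<1-\alpha$ and $T<\infty$. If $F$ is $C^1$, it satisfies the entropy inequality for every convex entropy pair.
\item Under Hypothesis \ref{Hyp:Small}, there is a bounded weak solution with $\tau>0$ almost surely, and
\[
\p(\tau=\infty)\geq1-CA^{-2},\qquad C=C(d,\alpha,F,K).
\]
\end{enumerate}
\end{Thm}

For a globally Lipschitz flux, solutions are always global, and Hypothesis \ref{Hyp:Small} is not needed.

\begin{Thm}\label{Thm:Lip}
Assume Hypothesis \ref{Hyp:Noise}. Let $F$ be globally Lipschitz on $\R^D$, let $A>0$, and let $U_0\in L^2(\T^d)$. Then \eqref{Eq:System} has a unique $L^2$ solution $U$. Moreover, for every $T<\infty$:
\begin{enumerate}
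\item $\E\int_0^T\|U\|^2_{H^r}\,dt<\infty$ for all $r<1-\alpha$.
\item Solutions with data $U_0,U_0'$ satisfy $\E\int_0^T\|U-U'\|_{L^2}^2\,dt\leq C\|U_0-U_0'\|^2_{H^{-\alpha}}$.
\item $U$ is the limit in $L^2(\Omega\times(0,T)\times\T^d)$ of the vanishing viscosity approximations \eqref{Eq:Viscous}, which are driven by smooth noise.
\item Let $\mathcal C\subset\R^D$ be closed and convex. Suppose there is $\Lambda>0$ such that $z\pm\Lambda^{-1}F^i(z)\in\mathcal C$ for all $z\in\mathcal C$ and all $i$. If $U_0$ takes values in $\mathcal C$, then so does $U$.
\end{enumerate}
\end{Thm}

Since the filtration may be the one generated by the $\beta_l$, the solutions are strong in the probabilistic sense.

\begin{Cor}\label{Cor:Gas}
Assume Hypothesis \ref{Hyp:Noise} and let $A>0$.
\begin{enumerate}
\item Theorem \ref{Thm:Main} applies to \eqref{Eq:Euler}, for any locally Lipschitz pressure law, whenever $\rho_0$, $\rho_0^{-1}$ and $u_0$ are bounded. It applies to the full Euler system of a polytropic gas if the initial temperature and its reciprocal are also bounded.
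\item Let $d=3$, and consider the ultra-relativistic Euler equations:
\[
U=(\mathcal E,m),\qquad F(U)=\Big(m,\ \frac{m\otimes m}{\mathcal E+p}+pI\Big),\qquad p=\frac{\sqrt{4\mathcal E^2-3|m|^2}-\mathcal E}{3},
\]
with $F(0)=0$. For all square integrable data with $|m_0|\leq\mathcal E_0$, there is a unique global $L^2$ solution with $|m|\leq\mathcal E$.
\end{enumerate}
\end{Cor}

These results have limits. For \eqref{Eq:Euler} we exclude vacuum, and we do not prove that the solution is global with probability one. We do not know whether Hypothesis \ref{Hyp:Small} can be removed. Our estimates degenerate as $A\to0$, so they say nothing about the deterministic equations.

\subsection{Plan of the Proof and Main Obstacles}
We use two devices, which have analogues in Smith's construction of weak solutions to the stochastic compressible Navier--Stokes equations \cite{Sm}.

The first is the averaged It\^o product rule. Following Lions \cite{Li}, Smith tests the momentum equation with a nonlocal function of the solution. He observes that the resulting identity is needed only in expectation, where the stochastic integrals disappear. In his setting, the useful term in this identity comes from the viscosity. We test with a smoothing operator of order $-2s$ applied to the solution, and the useful term comes from the It\^o correction, as in \cite{CM,GGM}. In expectation, the noise then acts like a dissipation of order $2-2\alpha$. This exceeds the order of the flux exactly when $\alpha<\frac12$, which gives uniqueness and Theorem \ref{Thm:Lip}.

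These are mean square estimates, while the Euler flux is singular at $\rho=0$ and superlinear at infinity. To construct a solution, we must keep $U$ in a compact subset of $\Oc$ at every point and every time. This is the main obstacle.

Here we use the second device, time splitting, another form of which Smith took from \cite{BV}. We treat the flux as a source and decompose it by frequency. For frequency $2^j$ we use time steps slightly shorter than $2^{-j}$, so that the source accumulated in a few steps is uniformly small. What was accumulated earlier is then evolved by the noise alone. One step of the noise makes it small in $L^2$. A second, independent step maps $L^2$ into $L^\infty$.

The construction has three layers. Section \ref{Sec:N} treats a linear equation with finitely many noise modes and contains both estimates. Section \ref{Sec:Lin} restores the full noise, and Section \ref{Sec:Lip} treats a Lipschitz flux. Section \ref{Sec:Proof} proves Theorem \ref{Thm:Main} and Corollary \ref{Cor:Gas}. A lattice computation is deferred to Appendix A.

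\section{Preliminaries}
\subsection{Notation}
Lebesgue measure on $\T^d$ is normalized to one, and $\|\cdot\|_p$ is the $L^p(\T^d)$ norm. For $r\in\R$ we set
\[
|f|_r^2=\sum_{n\neq0}|n|^{2r}|\hat f(n)|^2,\qquad s_*=\frac d2+1-\alpha.
\]
This seminorm increases with $r$. If $\Psi$ is Lipschitz, the description of Sobolev norms by differences gives
\begin{equation}\label{Eq:Comp}
|\Psi(f)|_r\leq C\operatorname{Lip}(\Psi)\,|f|_r,\qquad 0\leq r<1.
\end{equation}
We write $X_T$ for the progressively measurable elements of $L^2(\Omega\times(0,T);L^2(\T^d))$. Linear equations for vector valued unknowns are understood componentwise.

Let $I_N$ index the fields $\sigma_l$ with $|k|\leq N$. By symmetry,
\begin{equation}\label{Eq:Tail}
\sum_{l\notin I_N}\sigma_l(x)\otimes\sigma_l(x)=2\nu_NI,\qquad \nu_N>0,\qquad \nu_N\to0.
\end{equation}
The time change $t\mapsto A^{-2}t$ turns \eqref{Eq:Ito} into the same equation with intensity $1$ and flux $A^{-2}F$. We therefore take $A=1$ until Section \ref{Sec:Exist}.

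\subsection{Energy Estimates in Negative Norms}
For $\xi\neq\zeta$ in $\R^d$ define the symmetric kernel
\[
J(\xi,\zeta)=\frac{|\xi|^2|\zeta|^2-(\xi\cdot\zeta)^2}{|\xi-\zeta|^{d+2+2\alpha}}=\frac{|P_{\xi-\zeta}\,\xi|^2}{|\xi-\zeta|^{d+2\alpha}},
\]
and put $J(\xi,\xi)=0$. Since $\sigma_l\cdot\nabla f=\Div(\sigma_lf)$, formula \eqref{Eq:Cov} gives
\begin{equation}\label{Eq:Transfer}
\sum_l\big|\widehat{\sigma_l\cdot\nabla f}(n)\big|^2=\sum_{n'}J(n,n')|\hat f(n')|^2,\qquad \sum_{n'}J(n,n')=2\kappa|n|^2.
\end{equation}
The zero mode does not enter, because $J(n,0)=0$. For a positive weight $w$ on $\Z^d\setminus\{0\}$, let $\|f\|_w^2=\sum_{n\neq0}w(n)|\hat f(n)|^2$.

\begin{Prop}\label{Prop:Coercive}
Let $0<s<s_*$. There are $c>0$ and a weight $w$, comparable to $|n|^{-2s}$, such that for all $f\in H^{1-s}$
\begin{equation}\label{Eq:Coercive}
\sum_l\|\sigma_l\cdot\nabla f\|_w^2-2\kappa\|\nabla f\|_w^2\leq-c\,|f|^2_{1-\alpha-s}.
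\end{equation}
\end{Prop}
\begin{proof}
By \eqref{Eq:Transfer} and the symmetry of $J$, the left side equals
\[
\sum_{n\neq0}|\hat f(n)|^2\sum_{n'\neq0}J(n,n')\big(w(n')-w(n)\big).
\]
Choose $w$ as in Lemma \ref{Lem:Weight}. The sums converge absolutely, since the positive part of the inner sum is at most $2\kappa|n|^2w(n)$ and $f\in H^{1-s}$.
\end{proof}

\section{The $N$ Layer}\label{Sec:N}
The lowest layer is the linear equation
\begin{equation}\label{Eq:N}
dV+\Div G\,dt+\sum_{l\in I_N}\sigma_l\cdot\nabla V\,d\beta_l=\kappa\Delta V\,dt,\qquad V(0)=V_0.
\end{equation}
In Stratonovich form, it has viscosity $\nu_N>0$. For $G\in X_T$ and an $\F_0$ measurable $V_0\in L^2(\Omega;L^2)$, the variational theory \cite{LiR} therefore gives a unique solution in $L^2(\Omega;C([0,T];L^2)\cap L^2(0,T;H^1))$. Its spatial mean is constant. The aim of this section is the following pair of estimates.

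\begin{Thm}\label{Thm:N}
The constants below do not depend on $N$, $T$, $\lambda$, $\epsilon$, $V_0$ or $G$.
\begin{enumerate}
\item For $0<s<s_*$ and $\lambda\geq0$,
\begin{equation}\label{Eq:Energy}
\begin{split}
e^{-\lambda T}\E|V(T)|_{-s}^2&+\int_0^Te^{-\lambda t}\,\E\big[\lambda|V|_{-s}^2+|V|^2_{1-\alpha-s}\big]dt\\
&\leq C\,\E|V_0|_{-s}^2+C\int_0^Te^{-\lambda t}\,\E|G|^2_{\alpha-s}\,dt.
\end{split}
\end{equation}
\item Assume Hypothesis \ref{Hyp:Small}. There are $r\in(0,1-\alpha)$ and $b>0$ such that, if $V_0=0$ and $0<\epsilon\leq1$, then
\begin{equation}\label{Eq:Sup}
\E\sup_{t\leq T}\|V(t)\|_\infty\leq C\epsilon\,\|G\|_{L^\infty(\Omega\times(0,T)\times\T^d)}+C\epsilon^{-b}\Big(\int_0^T\E|G|_r^2\,dt\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{Thm}

\subsection{The Averaged It\^o Product Rule}
\begin{proof}[Proof of Part 1]
Take $w$ from Proposition \ref{Prop:Coercive}. Pair $V$ with the random test function whose Fourier coefficients are $w(n)\hat V(n)$, apply It\^o's product rule, and take expectations. This gives
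\[
\frac d{dt}\E\|V\|_w^2=\E\Big[\sum_{l\in I_N}\|\sigma_l\cdot\nabla V\|_w^2-2\kappa\|\nabla V\|_w^2\Big]-2\E\langle\Div G,V\rangle_w.
\]
Adding the missing modes increases the bracket, so it is at most $-c|V|^2_{1-\alpha-s}$. Also
\[
|\langle\Div G,V\rangle_w|\leq C|G|_{\alpha-s}|V|_{1-\alpha-s}.
\]
Apply Young's inequality, multiply by $e^{-\lambda t}$ and integrate.
\end{proof}

\subsection{Smoothing by the Noise Alone}
We first record the pathwise structure of \eqref{Eq:N}.

\begin{Lem}\label{Lem:Flow}
There are random operators $S_{t',t}$, $0\leq t'\leq t$, with the following properties.
\begin{enumerate}
\item $S_{t,t''}S_{t',t}=S_{t',t''}$. For $t'<t$, the operator $S_{t',t}$ has a continuous, nonnegative kernel with integral one in each variable. In particular, it is a contraction on every $L^p$.
\item $S_{t',t}$ depends only on the Brownian increments on $[t',t]$, and its law depends only on $t-t'$.
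\item If $-\Div G$ in \eqref{Eq:N} is replaced by a source $g\in X_T$, then almost surely, for all $t'\leq t$,
\[
V(t)=S_{t',t}V(t')+\int_{t'}^tS_{t'',t}\,g(t'')\,dt''.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
Finitely many smooth, divergence-free fields generate a Stratonovich flow $Y_t$ of smooth, volume preserving diffeomorphisms \cite{Ku}. By the It\^o--Wentzell formula, $v=V\circ Y_t$ solves
\[
\partial_tv=\nu_N\Div(B\nabla v)+g\circ Y_t,\qquad B=(\nabla Y_t)^{-1}(\nabla Y_t)^{-\top}.
\]
For each fixed $\omega$ this is a uniformly parabolic equation on bounded time intervals, with coefficients smooth in $x$ and continuous in $t$. Its fundamental solution, transported back by the flow, gives Parts 1 and 3. Part 2 follows by starting the flow at time $t'$.
\end{proof}

The constants in the next two lemmas do not depend on $N$.

\begin{Lem}\label{Lem:Smooth}
Let $0<s<s_*$ and $h>0$. For every $f\in L^2$ with mean zero,
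\[
\E\|S_{0,h}f\|_2^2\leq Ch^{-\frac s{1-\alpha}}|f|_{-s}^2.
\]
\end{Lem}
\begin{proof}
Let $V$ solve \eqref{Eq:N} with $G=0$ and mean zero data. Suppose $0\leq s'<s\leq s'+1-\alpha$, and put $\vartheta=\frac{s-s'}{1-\alpha}$. For $t\leq h$ we have $\E|V(h)|^2_{-s'}\leq C\E|V(t)|^2_{-s'}$. This follows from \eqref{Eq:Energy} if $s'>0$, and from the $L^2$ contraction if $s'=0$. Average over $t\in(0,h)$, interpolate, and use \eqref{Eq:Energy} again:
\[
\E|V(h)|^2_{-s'}\leq\frac Ch\int_0^h\big(\E|V|_{-s}^2\big)^{1-\vartheta}\big(\E|V|^2_{1-\alpha-s}\big)^{\vartheta}dt\leq Ch^{-\vartheta}\,\E|V_0|_{-s}^2.
\]
Finitely many such steps, on consecutive subintervals of equal length, lead from $s$ to $0$.
\end{proof}

Lemma \ref{Lem:Smooth} concerns one function at a time. The next lemma bounds an operator norm.

\begin{Lem}\label{Lem:Ultra}
For every $a>\frac d{2(1-\alpha)}$ and $0<h\leq1$,
\[
\E\|S_{0,h}\|^2_{L^2\to L^\infty}\leq Ch^{-a}.
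\]
\end{Lem}
\begin{proof}
Choose $s\in(\frac d2,s_*)$ with $a_0=\frac s{1-\alpha}<a$. Probability measures $\mu$ on $\T^d$ satisfy $|\mu|_{-s}\leq C$. Lemma \ref{Lem:Smooth}, mollification and Fatou's lemma give
\begin{equation}\label{Eq:Measure}
\E\|S_{0,h}\mu\|_2^2\leq C_0h^{-a_0}.
\end{equation}

\emph{Higher moments.} Let $R(y)=\|S_{0,h}\delta_y\|_2$. Divide $[0,h]$ into $M$ equal intervals. At the start of each interval, $S_{0,t}\delta_y$ is a probability measure which is independent of the future increments. By \eqref{Eq:Measure}, the conditional probability that its squared $L^2$ norm exceeds $2C_0(M/h)^{a_0}$ at the end of the interval is at most $\frac12$. The $L^2$ norm does not increase, so it can exceed this level at time $h$ only if it does so at the end of every interval. Hence
\[
\p\big(R(y)^2>2C_0(M/h)^{a_0}\big)\leq2^{-M}\qquad\text{for all }M\geq1.
\]
It follows that $\E R(y)^p\leq C_ph^{-pa_0/2}$ for every finite $p$. For $p>2$, the random variable $Z=\|R\|_p$ therefore satisfies
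\[
\E Z^2\leq C_ph^{-a_0}.
\]

\emph{Moser iteration.} Let $p'$ be the conjugate exponent and $\chi=2/p'\in(1,2)$. Minkowski's and H\"older's inequalities give $\|S_{0,h}f\|_2\leq Z\|f\|_{p'}$. Interpolating with the $L^\infty$ contraction, we find
\[
\|S_{0,h}\|_{L^{2\chi^i}\to L^{2\chi^{i+1}}}\leq Z^{\chi^{-i-1}},\qquad i\geq0.
\]
Now divide $[0,h]$ into consecutive intervals of lengths $2^{-i-1}h$, and let $Z_i$ be the variable $Z$ of the $i$th interval. Composing the bounds, and using the contraction property on the remaining time, gives
\[
\|S_{0,h}\|_{L^2\to L^\infty}\leq\liminf_{I\to\infty}\prod_{i<I}Z_i^{\chi^{-i-1}}.
\]
The $Z_i$ are independent. By the inequalities of Fatou and Jensen,
\[
\E\|S_{0,h}\|^2_{L^2\to L^\infty}\leq\prod_{i\geq0}\big(C_p\,2^{(i+1)a_0}h^{-a_0}\big)^{\chi^{-i-1}}=C\,h^{-\frac{a_0}{\chi-1}}.
\]
Since $\chi\to2$ as $p\to\infty$, the last exponent is less than $a$ for large $p$.
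\end{proof}

\subsection{Time Splitting and Conclusion of the Proof}
\begin{proof}[Proof of Part 2 of Theorem \ref{Thm:N}]
Take $a>\frac d{2(1-\alpha)}$, $0<s<\frac d2$ and $0<r<1-\alpha$, and set
\[
b=\frac12\Big(a+\frac s{1-\alpha}+1\Big),\qquad b_1=s+1-2\alpha+r.
\]
As $a$, $s$ and $r$ approach the endpoints $\frac d{2(1-\alpha)}$, $\frac d2$ and $1-\alpha$,
\[
b_1-b\longrightarrow\frac d2+2-3\alpha-\frac d{2(1-\alpha)}-\frac12=\frac{3(1-\alpha)(1-2\alpha)-d\alpha}{2(1-\alpha)}.
\]
The limit is positive by Hypothesis \ref{Hyp:Small}. Fix $a,s,r$ and $\delta>0$ such that $b_1>(1+\delta)b$.

Extend $G$ by zero for $t>T$. Write $\mathsf M=\|G\|_{L^\infty}$ and $\mathsf H^2=\int_0^\infty\E|G|_r^2\,dt$, and assume both are finite. Decompose $G$, minus its spatial mean, into smooth Littlewood--Paley pieces $G_j$ with frequencies comparable to $2^j$, $j\geq0$. Let $V_j$ solve \eqref{Eq:N} with zero data and with $G_j$ in place of $G$. Then $V=\sum_jV_j$ in $X_T$, and Bernstein's inequality gives $\|\Div G_j\|_\infty\leq C2^j\mathsf M$. Since $s+1-\alpha<s_*$, we may apply \eqref{Eq:Energy} with $s+1-\alpha$ in place of $s$:
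\begin{equation}\label{Eq:Piece}
\int_0^\infty\E|V_j|_{-s}^2\,dt\leq C\int_0^\infty\E|G_j|^2_{2\alpha-1-s}\,dt\leq C2^{-2jb_1}\mathsf H^2.
\end{equation}

Fix $j$ and a time step $h\in(0,1]$. By averaging over the offset, there is a deterministic $t_0\in[0,h)$ such that the times $t_i=t_0+ih$ satisfy
\begin{equation}\label{Eq:Grid}
\sum_{i\geq0}\E|V_j(t_i)|_{-s}^2\leq\frac1h\int_0^\infty\E|V_j|^2_{-s}\,dt.
\end{equation}
For $t<t_2$, Lemma \ref{Lem:Flow} gives $\|V_j(t)\|_\infty\leq Ch2^j\mathsf M$. For $t\in[t_{i+2},t_{i+3})$, it gives
\[
V_j(t)=S_{t_{i+2},t}\,S_{t_{i+1},t_{i+2}}\,S_{t_i,t_{i+1}}V_j(t_i)-\int_{t_i}^tS_{t',t}\Div G_j(t')\,dt'.
\]
Consequently
\[
\sup_{t\geq0}\|V_j(t)\|_\infty\leq Ch2^j\mathsf M+\Big(\sum_{i\geq0}\|S_{t_{i+1},t_{i+2}}\|^2_{L^2\to L^\infty}\,\|S_{t_i,t_{i+1}}V_j(t_i)\|_2^2\Big)^{1/2}.
\]
The three objects $V_j(t_i)$, $S_{t_i,t_{i+1}}$ and $S_{t_{i+1},t_{i+2}}$ are independent. By Lemmas \ref{Lem:Smooth} and \ref{Lem:Ultra}, the $i$th summand has expectation at most $Ch^{-a-\frac s{1-\alpha}}\E|V_j(t_i)|^2_{-s}$. With \eqref{Eq:Piece} and \eqref{Eq:Grid}, this yields
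\[
\E\sup_{t\geq0}\|V_j(t)\|_\infty\leq Ch2^j\mathsf M+Ch^{-b}2^{-jb_1}\mathsf H.
\]
Choose $h=\epsilon2^{-j(1+\delta)}$. Both terms are then summable in $j$, and their sum gives \eqref{Eq:Sup}.
\end{proof}

\section{The Linear Layer}\label{Sec:Lin}
We now send $N\to\infty$ to solve
\begin{equation}\label{Eq:Lin}
dV+\Div G\,dt+\sum_l\sigma_l\cdot\nabla V\,d\beta_l=\kappa\Delta V\,dt,\qquad V(0)=V_0.
\end{equation}
The equation is understood as in Parts 1 and 3 of Definition \ref{Def:Sol}.

\begin{Thm}\label{Thm:Lin}
Let $V_0\in L^2$ and $G\in X_T$.
\begin{enumerate}
\item The solutions $V^N$ of \eqref{Eq:N} converge in $X_T$ to a solution $V$ of \eqref{Eq:Lin}.
\item $V$ satisfies \eqref{Eq:Energy} with its first term omitted. Under Hypothesis \ref{Hyp:Small}, it satisfies \eqref{Eq:Sup} when $V_0=0$. If $G=0$ and $V_0$ takes values in a closed convex set, then so does $V$.
\item Suppose $V'$ solves \eqref{Eq:Lin} up to a stopping time $\tau\leq T$, and $1_{t\leq\tau}V'\in X_T$. Then $V'=V$ up to time $\tau$.
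\end{enumerate}
\end{Thm}

\subsection{$N\to\infty$ Convergence Step}
\begin{proof}[Proof of Parts 1 and 2]
By \eqref{Eq:Energy} with $s=\alpha$, the sequence $V^N$ is bounded in $L^2(\Omega\times(0,T);H^{1-2\alpha})$. Let $N<N'$. The difference $V^{N'}-V^N$ solves \eqref{Eq:N} with zero data, $G=0$, and the additional forcing
\[
-\sum_{l\in I_{N'}\setminus I_N}\sigma_l\cdot\nabla V^{N'}d\beta_l.
\]
These Brownian motions are independent of those indexed by $I_N$. Use the averaged product rule with the weight for $s=1<s_*$. By \eqref{Eq:Coercive} and \eqref{Eq:Tail},
\[
\E|V^{N'}(t)-V^N(t)|_{-1}^2\leq C\int_0^t\sum_{l\notin I_N}\E\|\sigma_lV^{N'}\|_2^2\,dt'\leq C\nu_N.
\]
Since $1-2\alpha>0$, interpolation shows that $V^N$ is a Cauchy sequence in $X_T$. Every term of the weak formulation passes to the limit; for the stochastic integrals, use the It\^o isometry and \eqref{Eq:Tail}. The equation then provides a version of the limit with continuous paths in $H^{-2}$.

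The estimates follow from Fatou's lemma along an almost everywhere convergent subsequence. For \eqref{Eq:Sup}, note that $t\mapsto\|V(t)\|_\infty$ is lower semicontinuous, so its supremum equals its essential supremum. Finally, the operators $S_{0,t}$ preserve closed convex sets of values, and this property passes to the limit.
\end{proof}

\subsection{Uniqueness Step}
\begin{proof}[Proof of Part 3]
Let $Y=V'-V$. It has mean zero, and each of its Fourier coefficients is a square integrable It\^o process up to time $\tau$. Thus
\[
\E|\hat Y(t\wedge\tau,n)|^2=\E\int_0^{t\wedge\tau}\Big[\sum_l\big|\widehat{\sigma_l\cdot\nabla Y}(n)\big|^2-2\kappa|n|^2|\hat Y(n)|^2\Big]dt'.
\]
Multiply by the weight $w(n)$ for $s=1$ and sum over $n$. Both series converge, because $1_{t\leq\tau}Y\in X_T$. By \eqref{Eq:Coercive}, $\E\|Y(t\wedge\tau)\|_w^2\leq0$.
\end{proof}

\section{The Lipschitz Layer}\label{Sec:Lip}
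This section proves Theorem \ref{Thm:Lip}. The viscous approximations in its statement are
\begin{equation}\label{Eq:Viscous}
dU^N+\Div F(U^N)\,dt+A\sum_{l\in I_N}\sigma_l\cdot\nabla U^N\circ d\beta_l=A^2\nu_N\Delta U^N\,dt,\qquad U^N(0)=U_0.
\end{equation}

\subsection{A Contraction}
Give $X_T$ the norm $\|V\|_{(\lambda)}^2=\int_0^Te^{-\lambda t}\E\|V\|_2^2\,dt$. With $\vartheta=\frac{1-2\alpha}{1-\alpha}>0$, Young's inequality gives
\[
\lambda^\vartheta\leq\lambda|n|^{-2\alpha}+|n|^{2-4\alpha}.
\]
So by \eqref{Eq:Energy} with $s=\alpha$, the solution of \eqref{Eq:N} or \eqref{Eq:Lin} with zero data satisfies
\begin{equation}\label{Eq:Contract}
\|V\|^2_{(\lambda)}\leq C\lambda^{-\vartheta}\|G\|^2_{(\lambda)}.
\end{equation}
Let $\Phi_N(G)$ and $\Phi_\infty(G)$ denote the solutions of \eqref{Eq:N} and \eqref{Eq:Lin} with data $U_0$. Let $\mathcal G:L^2\to L^2$ be any Lipschitz map. By \eqref{Eq:Contract}, the map $\Phi_N\circ\mathcal G$ is a $\frac12$-contraction of $X_T$ for all $N\leq\infty$, once $\lambda$ is large in terms of $\operatorname{Lip}(\mathcal G)$. Its fixed point $U^*$ satisfies
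\begin{equation}\label{Eq:Fixed}
\|U^*-V\|_{(\lambda)}\leq2\|\Phi_N(\mathcal G(V))-V\|_{(\lambda)}\qquad\text{for all }V\in X_T.
\end{equation}

\subsection{Proof of Theorem \ref{Thm:Lip}}
By Theorem \ref{Thm:Lin}, the $L^2$ solutions on $[0,T]$ are exactly the fixed points of $\Phi_\infty\circ F$. This proves existence and uniqueness for every $T$.

\emph{Regularity.} Suppose $U\in L^2(\Omega\times(0,T);H^r)$ with $0\leq r<1$. By \eqref{Eq:Comp}, $F(U)$ belongs to the same space. Then \eqref{Eq:Energy} gives $U\in L^2(\Omega\times(0,T);H^{1-\alpha-s})$ for every $s\in(0,s_*)$ with $s\geq\alpha-r$. Each application gains $1-2\alpha$ derivatives, up to the limit $1-\alpha$. Finitely many applications prove Part 1.

\emph{Stability.} Apply \eqref{Eq:Fixed} with $N=\infty$, $U^*=U$ and $V=U'$. The difference on the right solves \eqref{Eq:Lin} with $G=0$ and data $U_0-U_0'$. Its mean is constant, and the rest is bounded by \eqref{Eq:Energy} with $s=\alpha$. This proves Part 2.

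\emph{Vanishing viscosity.} The solution of \eqref{Eq:Viscous} is the fixed point of $\Phi_N\circ F$. Since $\Phi_N(F(U))\to U$ by Theorem \ref{Thm:Lin}, Part 3 follows from \eqref{Eq:Fixed} with $V=U$.

\emph{Invariant sets.} We use the Lax--Friedrichs splitting, as in \cite{PS}. Let $e_1,\dots,e_d$ be the standard basis. For $\ell>0$ define
\[
\mathcal G_\ell^i(V)(x)=\frac1{2\ell}\int_0^\ell\Big[\big(F^i(V)-\Lambda V\big)(x+ye_i)+\big(F^i(V)+\Lambda V\big)(x-ye_i)\Big]dy.
\]
These maps are Lipschitz on $L^2$, uniformly in $\ell$, and $\mathcal G_\ell(U)\to F(U)$ in $X_T$ as $\ell\to0$. By \eqref{Eq:Contract} and \eqref{Eq:Fixed}, the fixed point $U^{N,\ell}$ of $\Phi_N\circ\mathcal G_\ell$ converges to $U$ as $N\to\infty$ and $\ell\to0$.

A direct computation gives $\Div\mathcal G_\ell(V)=\mu(V-\mathcal RV)$, where $\mu=d\Lambda/\ell$ and
\[
\mathcal RV(x)=\frac1{2d}\sum_{i=1}^d\Big[\big(V-\Lambda^{-1}F^i(V)\big)(x+\ell e_i)+\big(V+\Lambda^{-1}F^i(V)\big)(x-\ell e_i)\Big].
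\]
By assumption, $\mathcal R$ preserves functions with values in $\mathcal C$. By Lemma \ref{Lem:Flow},
\[
U^{N,\ell}(t)=e^{-\mu t}S_{0,t}U_0+\int_0^t\mu e^{-\mu(t-t')}S_{t',t}\,\mathcal RU^{N,\ell}(t')\,dt'.
\]
For fixed $\omega$, this Volterra equation in $L^2$ has a unique solution, which is the limit of the Picard iterates starting from $U_0$. Every iterate is an average of elements of $\mathcal C$. Hence $U^{N,\ell}$ takes values in $\mathcal C$, and so does $U$. \qed

\section{Proof of the Main Result}\label{Sec:Proof}
The convex hull of a compact subset of $\Oc$ is again a compact subset of $\Oc$. We may therefore assume that $K$ and $K'$ are convex. The restriction of $F$ to such a set has a bounded, Lipschitz extension to $\R^D$.

\subsection{Uniqueness and Regularity}
Let $(U,\tau)$ be a bounded weak solution with values in $K'$, and let $\tilde F$ be a Lipschitz extension of $F|_{K'}$. Let $\tilde U$ be the $L^2$ solution with flux $\tilde F$ and data $U_0$. Let $V$ solve \eqref{Eq:Lin} with zero data and
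\[
G=1_{t\leq\tau}\big(\tilde F(U)-\tilde F(\tilde U)\big).
\]
By Part 3 of Theorem \ref{Thm:Lin}, $V=U-\tilde U$ up to time $\tau\wedge T$. For large $\lambda$, \eqref{Eq:Contract} gives
\[
\|1_{t\leq\tau}(U-\tilde U)\|_{(\lambda)}\leq\|V\|_{(\lambda)}\leq\tfrac12\|1_{t\leq\tau}(U-\tilde U)\|_{(\lambda)}.
\]
So $U=\tilde U$ up to time $\tau$. Given two solutions, we use the same $K'$ and $\tilde F$ for both. This proves Part 1 of Theorem \ref{Thm:Main}. The regularity in Part 2 follows from Theorem \ref{Thm:Lip}.

\subsection{The Entropy Inequality}
Keep the same notation, and let $(\eta,q)$ be a convex entropy pair.

We first extend $\eta$. Let $f$ be smooth and vanish on $(-\infty,0]$, with $f''>0$ on $(0,\infty)$ and with $f',f''$ bounded. The function
\[
\zeta(z)=\int_{\mathbb S^{D-1}}f\Big(z\cdot e-\max_{z'\in K'}z'\cdot e\Big)\,de
\]
is convex, vanishes on $K'$ together with its gradient, and has a positive definite Hessian outside $K'$. Take $\chi\in C_c^\infty(\Oc)$ equal to one near $K'$. For a large constant $L$, the function $\tilde\eta=\chi\eta+L\zeta$ is convex on $\R^D$. It has bounded first and second derivatives, and it agrees with $\eta$ to first order on $K'$.

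Let $G=\tilde F(\tilde U)$ and $V^N=\Phi_N(G)$, so that $V^N\to\tilde U$ in $X_T$. Fix $r\in(\frac12,1-\alpha)$. By Theorem \ref{Thm:Lip}, \eqref{Eq:Comp} and \eqref{Eq:Energy}, $G$ and $V^N$ are bounded in $L^2(\Omega\times(0,T);H^r)$. It\^o's formula gives
\[
\begin{split}
&\int\big[\tilde\eta(U_0)-\tilde\eta(V^N(t))\big]\varphi-\int_0^t\big\langle\Div G,\varphi D\tilde\eta(V^N)\big\rangle+\kappa\int_0^t\!\!\int\tilde\eta(V^N)\Delta\varphi\\
&\qquad+\sum_{l\in I_N}\int_0^t\!\!\int\tilde\eta(V^N)\,\sigma_l\cdot\nabla\varphi\,dx\,d\beta_l=\nu_N\sum_{i=1}^d\int_0^t\!\!\int\varphi\,D^2\tilde\eta(V^N)[\partial_iV^N,\partial_iV^N].
\end{split}
\]
The right side is nonnegative and nondecreasing in $t$. We have $\tilde\eta(V^N)\to\til{\eta}(\tilde U)$ in $X_T$. By \eqref{Eq:Comp} and interpolation, $D\tilde\eta(V^N)\to D\tilde\eta(\tilde U)$ in $L^2(\Omega\times(0,T);H^{1/2})$, while $\Div G\in L^2(\Omega\times(0,T);H^{-1/2})$. So the left side converges in $L^1(\Omega\times(0,T))$, and its limit has a nonnegative, nondecreasing version.

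For $t\leq\tau$ we have $\tilde U=U\in K'$. To identify the limit with \eqref{Eq:Entropy}, it remains to show that
\[
-\big\langle\Div F(v),\varphi D\eta(v)\big\rangle=\int q(v)\cdot\nabla\varphi\qquad\text{for }v\in H^r\text{ with values in }K'.
\]
This holds for smooth $v$ by the chain rule. For general $v$, the mollifications $v_\delta$ take values in $K'$. The functions $F(v_\delta)$ and $D\eta(v_\delta)$ are bounded in $H^r$ and converge in $L^2$, hence in $H^{1/2}$. The identity therefore passes to the limit, and Part 2 is proved.

\subsection{Existence}\label{Sec:Exist}
We now keep track of $A$. After the time change, the intensity is one and the flux is $A^{-2}F$. Choose $\delta>0$ such that the closed $\delta$-neighborhood $K_\delta$ of $K$ lies in $\Oc$. Let $\tilde F$ be a bounded, Lipschitz extension of $F|_{K_\delta}$, and let $U$ be the $L^2$ solution with flux $A^{-2}\tilde F$.

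Write $U=U^\flat+V$. Here $U^\flat$ solves \eqref{Eq:Lin} with data $U_0$ and $G=0$, while $V$ solves it with zero data and $G=A^{-2}\tilde F(U)$. By Theorem \ref{Thm:Lin}, $U^\flat$ takes values in $K$. Define
\[
\tau=\inf\{t\geq0:\|V(t)\|_\infty>\delta\}.
\]
The process $\|V(t)\|_\infty$ is adapted and lower semicontinuous, so $\tau$ is a stopping time. Up to time $\tau$, $U$ takes values in $K_\delta$, where $\tilde F=F$. Thus $(U,\tau)$ is a bounded weak solution, and
\begin{equation}\label{Eq:Markov}
\p(\tau<T)\leq\delta^{-1}\,\E\sup_{t\leq T}\|V(t)\|_\infty.
\end{equation}

Let $r$ be the exponent in \eqref{Eq:Sup}. By Theorem \ref{Thm:Lip} and \eqref{Eq:Comp}, $\int_0^T\E|G|_r^2\,dt\to0$ as $T\to0$. Send $T\to0$ and then $\epsilon\to0$ in \eqref{Eq:Sup}. The right side of \eqref{Eq:Markov} tends to zero, so $\tau>0$ almost surely.

For the global statement, apply \eqref{Eq:Energy} to $U$ with $\lambda=0$ and $s=1-\alpha-r$. Since $\alpha-s<r$, \eqref{Eq:Comp} gives
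\[
\int_0^T\E|U|_r^2\,dt\leq C|U_0|_0^2+CA^{-4}\int_0^T\E|U|_r^2\,dt,
\]
with $C$ independent of $T$ and $A$. For large $A$ the last term can be absorbed, so $\int_0^\infty\E|G|_r^2\,dt\leq CA^{-4}$. Also $\|G\|_{L^\infty}\leq CA^{-2}$. Now \eqref{Eq:Sup} with $\epsilon=1$ and \eqref{Eq:Markov} give $\p(\tau<\infty)\leq CA^{-2}$. For the remaining values of $A$ this holds after enlarging $C$. Theorem \ref{Thm:Main} is proved. \qed

\subsection{Proof of Corollary \ref{Cor:Gas}}
For \eqref{Eq:Euler}, take $\Oc=\{(\rho,m):\rho>0\}$. For the full Euler system, with total energy density $\mathcal E$, take
\[
\Oc=\Big\{(\rho,m,\mathcal E):\rho>0,\ \mathcal E>\frac{|m|^2}{2\rho}\Big\}.
\]
Both sets are open and convex, and the fluxes are locally Lipschitz on them. This proves Part 1.

For Part 2, let $\mathcal C=\{|m|\leq\mathcal E\}$. The flux is homogeneous of degree one and smooth near $\mathcal C\setminus\{0\}$. It is therefore Lipschitz on the convex cone $\mathcal C$, and we extend it to a Lipschitz map on $\R^4$.

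For $U\in\mathcal C\setminus\{0\}$, put $H=\mathcal E+p$ and $v=m/H$. The formula for $p$ gives $p\geq0$ and $1-|v|^2=4p/H$. With $c_\pm=1\pm v_i$,
\[
U\pm F^i(U)=\big(Hc_\pm-p,\ Hc_\pm v\pm pe_i\big).
\]
We have $Hc_\pm\geq\frac12H(1-|v|^2)=2p$, and
\[
(Hc_\pm-p)^2-|Hc_\pm v\pm pe_i|^2=2Hp\,c_\pm^2\geq0.
\]
Hence $U\pm F^i(U)\in\mathcal C$, and Theorem \ref{Thm:Lip} applies with $\Lambda=1$. \qed

\appendix
\section{A Weight on the Lattice}
The sign of the integral below is found by an inversion, as in the computation of sharp fractional Hardy constants \cite{FS}.

\begin{Lem}\label{Lem:Weight}
Let $0<s<s_*$. There are $n_0\geq1$ and $c>0$ such that $w(n)=\max(|n|,n_0)^{-2s}$ satisfies
\begin{equation}\label{Eq:Weight}
-2\kappa|n|^2w(n)\leq\sum_{n'\neq0}J(n,n')\big(w(n')-w(n)\big)\leq-c\,|n|^{2-2\alpha-2s}\qquad\text{for all }n\neq0.
\end{equation}
\end{Lem}
\begin{proof}
The lower bound follows from \eqref{Eq:Transfer}. For the upper bound, first take $w_0(n)=|n|^{-2s}$, and let $e=n/|n|$. By homogeneity,
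\[
\sum_{n'\neq0}J(n,n')\big(w_0(n')-w_0(n)\big)=|n|^{2-2\alpha-2s}\,\frac1{|n|^d}\sum_{\zeta\in|n|^{-1}\Z^d\setminus\{0,e\}}J(e,\zeta)\big(|\zeta|^{-2s}-1\big).
\]
The summand is continuous away from $0$ and $e$. Uniformly in $e$, it is
\[
O\big(|\zeta|^{2-2s}\big)\text{ near }0,\qquad O\big(|\zeta-e|^{1-d-2\alpha}\big)\text{ near }e,\qquad O\big(|\zeta|^{-d-2\alpha}\big)\text{ at infinity}.
\]
These bounds are integrable, since $s<\frac d2+1$ and $0<\alpha<\frac12$. Both singular points are omitted lattice points, so small neighborhoods of them contribute little to the Riemann sum, uniformly in $n$. The same is true of a neighborhood of infinity. As $|n|\to\infty$, the Riemann sum therefore converges to
\[
\mathcal I=\int_{\R^d}J(e,\zeta)\big(|\zeta|^{-2s}-1\big)\,d\zeta,
\]
which does not depend on the unit vector $e$.

The inversion $\zeta^*=\zeta/|\zeta|^2$ satisfies $J(e,\zeta^*)=|\zeta|^{d-2+2\alpha}J(e,\zeta)$ and $d\zeta^*=|\zeta|^{-2d}d\zeta$. Applying it to the region $|\zeta|>1$, we obtain
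\[
\mathcal I=\int_{|\zeta|<1}J(e,\zeta)\big(|\zeta|^{-2s}-1\big)\big(1-|\zeta|^{2s-2s_*}\big)\,d\zeta<0.
\]
So there is $n_0$ such that $w_0$ satisfies the upper bound in \eqref{Eq:Weight} for $|n|\geq n_0$.

Now let $w=\min(w_0,n_0^{-2s})$. For $|n|\geq n_0$ we have $w(n)=w_0(n)$, and $w\leq w_0$ everywhere, so the bound persists. For each of the finitely many $n$ with $0<|n|<n_0$, the weight is maximal at $n$, so every term of the sum is nonpositive. The terms with $|n'|>n_0$ and $n'$ not parallel to $n$ are strictly negative. Decreasing $c$ completes the proof.
\end{proof}

\end{document}
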